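\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{subproof}
  {\begin{proof}\renewcommand{\qedsymbol}{$\blacksquare$}}
  {\end{proof}}

\DeclareMathOperator{\dagw}{\mathbf{dagw}}
\DeclareMathOperator{\kw}{\mathbf{kw}}
\DeclareMathOperator{\vis}{\mathbf{vis}}
\DeclareMathOperator{\inr}{\mathbf{inert}}
\DeclareMathOperator{\ent}{\mathbf{ent}}
\DeclareMathOperator{\reach}{\mathsf{reach}}

\title{A quadratic bound on the cost of monotonicity for DAG-width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
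\maketitle

\begin{abstract}
By a 1993 theorem of Seymour and Thomas, cops who can catch a visible robber in a graph can do so \emph{monotonically}, that is, without ever giving ground back to him. In digraphs the monotone game defines DAG-width, and Kreutzer and Ordyniak showed that it may require more cops than the unrestricted game. It has been open whether the gap is bounded by any function. We prove that if $k$ cops can catch a visible robber in a digraph, then $20k^2+8k$ cops can catch him monotonically. The proof also bounds DAG-width quadratically in terms of entanglement. For the inert robber game, which defines Kelly-width, the answer is the opposite. We construct digraphs of DAG-width at most~$7$ and arbitrarily large Kelly-width in which $14$ cops catch an inert robber. This disproves a conjecture of Hunter and Kreutzer.
\end{abstract}

\section{Introduction}

Cops and robber games are the main tool by which treewidth has been carried over to directed graphs. The \emph{visible game} with $k$ cops is played on a digraph $D$ as follows. For $X\subseteq V(D)$, let $\reach_X(Z)$ be the set of vertices that can be reached from $Z$ by a directed path in $D-X$. The cops start at $X_0=\emptyset$ and the robber picks a vertex~$r_0$. From a position $(X_i,r_i)$:
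\begin{enumerate}
\item the cops announce a set $X_{i+1}$ of at most $k$ vertices;
\item the robber runs to a vertex $r_{i+1}\in\reach_{X_i\cap X_{i+1}}(r_i)$; and
\item the cops win if $r_{i+1}\in X_{i+1}$.
\end{enumerate}
We write $\vis(D)$ for the least number of cops that have a winning strategy. A play is \emph{monotone} if the sets $\reach_{X_i}(r_i)$ form a non-increasing sequence and the cops never return to a vertex that they have left. The least number of cops that can win by monotone plays is the \emph{DAG-width} $\dagw(D)$. Berwanger, Dawar, Hunter, Kreutzer, and Obdr\v{z}\'alek~\cite{BDHKO} proved that this number is the minimum width of a DAG-decomposition of $D$, and we take the game as the definition.

Monotone strategies thus correspond to decompositions, whereas lower bounds naturally come from ways for the robber to escape forever. In undirected graphs the two sides meet.

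\begin{theorem}[\cite{ST}]\label{th:st}
If $D$ is obtained from a graph $G$ by replacing each edge with two opposite arcs, then $\vis(D)$ and $\dagw(D)$ both equal the treewidth of $G$ plus one.
\end{theorem}

The question whether $\vis$ and $\dagw$ agree on all digraphs goes back to the introduction of DAG-width in 2006 (see~\cite{BDHKO}). Kreutzer and Ordyniak answered it negatively.

\begin{theorem}[\cite{KO}]\label{th:ko}
For every integer $p\ge2$ there is a digraph $D$ with $\vis(D)\le 3p-1$ and $\dagw(D)\ge 4p-2$.
\end{theorem}

What remained was the problem of the \emph{cost of monotonicity}: is $\dagw(D)$ bounded by any function of $\vis(D)$~\cite{KO,AKKRS}? Such bounds are known for the games associated with directed treewidth~\cite{JRST} and directed pathwidth~\cite{Barat}. For DAG-width, the strongest result that we are aware of is due to Amiri, Kaiser, Kreutzer, Rabinovich, and Siebertz~\cite{AKKRS}. They showed that $\dagw(D)=O(k^2)$ if $k$ cops have a winning strategy that already satisfies a relaxed condition called \emph{weak monotonicity}. We solve the problem by proving a bound of the same order for arbitrary strategies.

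\begin{theorem}\label{th:main}
Every digraph $D$ with $\vis(D)\le k$ satisfies $\dagw(D)\le 20k^2+8k$.
\end{theorem}

We do not know whether a linear bound holds.

Our proof applies to two other games. In the \emph{inert game} the robber is invisible and moves only when a cop is about to land on him. A strategy for $k$ cops is a sequence $X_0=\emptyset,X_1,\dots,X_t$ of sets of size at most $k$. It defines the \emph{contaminated} sets $R_0=V(D)$ and
\[
R_{i+1}=\bigl(R_i\cup\reach_{X_i\cap X_{i+1}}(R_i\cap X_{i+1})\bigr)\setminus X_{i+1}.
\]
The strategy wins if $R_t=\emptyset$, and it is monotone if $R_{i+1}\subseteq R_i$ for all~$i$. We denote by $\inr(D)$ the least number of cops with a winning strategy. Hunter and Kreutzer~\cite{HK} showed that the least number with a monotone winning strategy is the \emph{Kelly-width} $\kw(D)$.

In the \emph{entanglement game}~\cite{BGKR} the robber picks a starting vertex and the cops start outside the digraph. At each turn the cops may move one of their number to the robber's vertex, after which he must follow an arc to a vertex without a cop. The \emph{entanglement} $\ent(D)$ is the least number of cops that can force him to get stuck.

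\begin{theorem}\label{th:others}
Every digraph $D$ with $\inr(D)\le k$ or $\ent(D)\le k-1$ satisfies $\dagw(D)\le 20k^2+8k$.
\end{theorem}

Hunter and Kreutzer~\cite{HK} conjectured that DAG-width and Kelly-width lie within constant factors of each other. The inequality $\dagw(D)=O(\kw(D)^2)$ was proved in~\cite{AKKRS}. To our knowledge, it was open whether $\kw(D)$ is bounded by any function of $\dagw(D)$, and likewise whether it is bounded by any function of $\inr(D)$ (see~\cite{KO,AKKRS}). We show that neither bound exists.

\begin{theorem}\label{th:kelly}
For every integer $m\ge1$ there is a digraph $D_m$ with $\dagw(D_m)\le7$, $\inr(D_m)\le14$, and $\kw(D_m)\ge m+2$.
\end{theorem}

The idea behind Theorem~\ref{th:main} comes from the construction of lean tree-cut decompositions by Giannopoulou, Kwon, Raymond, and Thilikos~\cite{GKRT}, which follows Thomas~\cite{Thomas} and Bellenbaum and Diestel~\cite{BD}. Its key step is that a whole decomposition can be restricted to one side of a minimum cut without enlarging any of its cuts. Such a cut can then be used to improve the decomposition, so an extremal decomposition has a Menger-like property. The same uncrossing underlies the classical monotonicity proofs~\cite{BS,ST} and Nagamochi's work on linear layouts~\cite{Nagamochi}. Extremal minimum cuts are also an ingredient of~\cite{AKKRS}.

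We apply this restriction to decompositions whose parts may overlap. These can be extracted from any winning strategy, but following them leaves cops inside the part where the robber is, and those cops cannot be lifted. We bound their number by maintaining a Menger-like property: no small cut encloses many of them. To maintain it we weigh the size of a cut against the number of cops that it encloses, in the spirit of expander trimming~\cite{SW}.

\section{Preliminaries}

\paragraph*{Digraphs}
Digraphs are finite, non-empty, and have no loops. Throughout, $D$ is a digraph with vertex set $V$, and $k$ is a positive integer. The \emph{boundary} $\partial Z$ of $Z\subseteq V$ is the set of vertices outside $Z$ that have an in-neighbor in $Z$. We set $f(Z)=|\partial Z|$. The function $Z\mapsto|Z\cup\partial Z|$ counts the elements of a union, so $f$ is \emph{submodular}:
\[
f(Z\cap Z')+f(Z\cup Z')\le f(Z)+f(Z').
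\]
We freely use three simple facts. We have $\partial(Z\cup Z')\subseteq\partial Z\cup\partial Z'$. If $Z\subseteq Z'$, then $\partial Z\subseteq Z'\cup\partial Z'$. The boundary of $\reach_X(Z)$ is contained in~$X$.

\paragraph*{Monotone strategies}
Our strategies for the visible game consist of steps of the following form.

\begin{definition}[round]\label{def:round}
Suppose that the robber is in a set $U$ and the cops occupy $\partial U$. Let $S\subseteq U$, possibly empty. In the \emph{round with landing set $S$}, the cops first move to $\partial U\cup S$. If the robber is not caught, he is now at a vertex $v\in U\setminus S$. Let $U'$ be the set of vertices reachable from $v$ in $D[U\setminus S]$. The cops then move to $\partial U'$. We call $U'$ the \emph{outcome} of the round.
\end{definition}

\begin{remark}\label{rem:round}
The round uses $f(U)+|S|$ cops, and its outcome satisfies
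\begin{equation}\label{eq:round}
U'\subseteq U\setminus S\qquad\text{and}\qquad\partial U'\subseteq\partial U\cup S.
\end{equation}
The first move only adds cops. The second only removes cops that the robber cannot reach, so he stays in $U'$. Moreover, a vertex that has been occupied lies in no later outcome. Hence every play that starts with $U=V$ and consists of rounds is monotone.
\end{remark}

\paragraph*{Constructible sets}
The next definition describes the decompositions with overlapping parts that we use.

\begin{definition}[constructible set]\label{def:constr}
The empty set is \emph{$k$-constructible}. A non-empty set $B\subseteq V$ is \emph{$k$-constructible} if $f(B)\le k$ and there are $k$-constructible proper subsets $B_1,B_2$ of $B$ such that
\begin{itemize}
\item either $B=B_1\cup B_2$;
\item or $B_2=\emptyset$ and $|B\setminus B_1|=1$.
\end{itemize}
We call $(B_1,B_2)$ a \emph{splitting} of $B$. A set is \emph{$k$-covered} if it is contained in a $k$-constructible set.
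\end{definition}

We omit $k$ when it is clear. By definition, the union of two constructible sets is constructible provided that its boundary has size at most $k$. The same holds for a constructible set with one vertex added.

A set $T\subseteq B$ is \emph{tight in $B$} if $f(T)\le f(Z)$ whenever $T\subseteq Z\subseteq B$. The following lemma is our version of the restriction step of~\cite{GKRT}.

\begin{lemma}\label{lem:restrict}
If $B$ is constructible and $T$ is tight in $B$, then $T$ is constructible.
\end{lemma}

\begin{proof}
We show by induction on $|B'|$ that $B'\cap T$ is constructible for every constructible $B'\subseteq B$. The case $B'=\emptyset$ is trivial. Otherwise, tightness gives $f(B'\cup T)\ge f(T)$, and so $f(B'\cap T)\le f(B')\le k$ by submodularity. Let $(B_1,B_2)$ be a splitting of $B'$. The sets $B_1\cap T$ and $B_2\cap T$ are constructible by induction. The set $B'\cap T$ is either their union or $B_1\cap T$ with one vertex added, so it is constructible. Taking $B'=B$ proves the lemma.
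\end{proof}

\begin{lemma}\label{lem:union}
Let $Z_1$ be covered, and let $Z_2$ be covered or a singleton. If $f(Z_1\cup Z_2)\le k$, then $Z_1\cup Z_2$ is covered.
\end{lemma}

\begin{proof}
For a covered set $Z$, choose a constructible set $\widehat Z\supseteq Z$ with $f(\widehat Z)$ minimum. A set that minimizes $f$ among the sets between $Z$ and $\widehat Z$ is tight in $\widehat Z$, hence constructible by Lemma~\ref{lem:restrict}. Therefore $\widehat Z$ itself attains this minimum. For every $W\supseteq Z$ we obtain
\begin{equation}\label{eq:hat}
f(W\cup\widehat Z)\le f(W)+f(\widehat Z)-f(W\cap\widehat Z)\le f(W).
\end{equation}
In particular, $f(\widehat Z_1\cup Z_2)\le f(Z_1\cup Z_2)\le k$. If $Z_2$ is a singleton, then $\widehat Z_1\cup Z_2$ is constructible. If $Z_2$ is covered, a second application of~\eqref{eq:hat} gives $f(\widehat Z_1\cup\widehat Z_2)\le k$, so $\widehat Z_1\cup\widehat Z_2$ is constructible.
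\end{proof}

\begin{lemma}\label{lem:escape}
Let $W,X\subseteq V$ with $\partial W\subseteq X$ and $|X|\le k$. If $W$ is not covered, then some strong component of $D[W\setminus X]$ is not covered.
\end{lemma}

\begin{proof}
List the strong components of $D[W\setminus X]$ as $C_1,\dots,C_t$ so that no arc goes from $C_i$ to $C_j$ when $i<j$. Continue the list with the singletons of $W\cap X$. The union of any initial segment of this list has its boundary in $X$. If all the $C_i$ were covered, repeated application of Lemma~\ref{lem:union} would show that $W$ is covered.
\end{proof}

\section{The proof of Theorems~\ref{th:main} and~\ref{th:others}}

Most of this section is spent showing that $\dagw(D)\le20k^2+8k$ whenever $V$ is $k$-constructible (Lemma~\ref{lem:strategy}). The cops maintain an invariant that bounds the boundary of the robber's territory, and Lemma~\ref{lem:step} shows that they can make progress while keeping it. At the end of the section we prove that a winning strategy in any of the three games makes $V$ constructible (Lemma~\ref{lem:games}).

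Set $\mu=5k$. For $Y,Z\subseteq V$ we define
\[
g_Y(Z)=|Y\cap Z|-\mu f(Z)\qquad\text{and}\qquad h_Y(Z)=|Y\cap Z|-2\mu f(Z).
\]
Since $f$ is submodular, we have
\begin{equation}\label{eq:super}
g_Y(Z\cap Z')+g_Y(Z\cup Z')\ge g_Y(Z)+g_Y(Z').
\end{equation}

\begin{definition}[good and closed sets]\label{def:good}
A set $A$ is \emph{$Y$-good} if $A=F_1\cup\dots\cup F_t$ for some $t\ge0$ and constructible sets $F_1,\dots,F_t$ such that $g_Y(F_1\cup\dots\cup F_i)\ge0$ for all $i\le t$. For $B\subseteq V$, a set $A$ is \emph{$(Y,B)$-closed} if $g_Y(A\cup Z)<g_Y(A)$ for every $Z\subseteq B$ with $Z\not\subseteq A$.
\end{definition}

The empty set is $Y$-good. Every $Y$-good set $A$ has $g_Y(A)\ge0$, and therefore
\begin{equation}\label{eq:good}
f(A)\le |Y|/\mu.
\end{equation}

\begin{definition}[configuration]\label{def:conf}
A \emph{configuration} is a quadruple $(A,B,Y,P)$ of subsets of $V$ such that:
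\begin{enumerate}
\item[(C1)] $B$ is constructible, $A$ is constructible or $Y$-good, and $A$ is $(Y,B)$-closed;
\item[(C2)] $|Y|\le2\mu k$, and $h_Y(Z)\le0$ for every $Z\subseteq A$; and
\item[(C3)] $P\subseteq B\setminus A$, and $h_Y(Z)+|P\cap Z|\le h_Y(Z\cap A)$ for every $Z\subseteq B$.
\end{enumerate}
Its \emph{size} is $|A\cup B|$. It \emph{controls} a set $U\subseteq V$ if
\begin{equation}\label{eq:control}
U\subseteq A\cup B,\qquad U\cap\partial A=\emptyset,\qquad\text{and}\qquad\partial U\cap(A\cup B)\subseteq Y\cup P.
\end{equation}
\end{definition}

Informally, the cops are trying to confine the robber to $B$ by shrinking~$A$. The set $Y$ accounts for the cops left over from earlier stages, and $P$ for those dropped inside $B$ during the current attempt. Condition (C2) is the Menger-like property announced in the introduction: a subset of $A$ with boundary of size $s$ contains at most $2\mu s$ vertices of~$Y$. Condition (C3) ensures that $Y\cup P$ will have this property inside $B$.

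\begin{lemma}\label{lem:step}
Let $U$ be a non-empty set controlled by a configuration of size $n$. Then $f(U)\le20k^2+3k$. Moreover, there is a set $S\subseteq U$ with $|S|\le5k$ such that every outcome of the round with landing set $S$ is controlled by a configuration of size less than~$n$.
\end{lemma}

\begin{proof}
Let $(A,B,Y,P)$ be the given configuration. By (C2) and (C3),
\begin{equation}\label{eq:sparse}
|Y\cap Z|+|P\cap Z|\le2\mu f(Z)\qquad\text{for every }Z\subseteq B.
\end{equation}
Taking $Z=B$ gives $|Y\cap B|+|P|\le2\mu k$. By (C1), (C2), and~\eqref{eq:good}, we have $f(A)\le2k$ and $f(B)\le k$. Now~\eqref{eq:control} yields
\[
f(U)\le|Y|+|P|+f(A\cup B)\le4\mu k+3k=20k^2+3k,
\]
which is the first assertion. We prove the second through several sublemmas, whose proofs are closed by the symbol~$\blacksquare$.

\begin{sublemma}\label{sl:reset}
If $A\subseteq B$, then $(B,\emptyset,(Y\cap B)\cup P,\emptyset)$ is a configuration of size $n$ that controls~$U$.
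\end{sublemma}

\begin{subproof}
The sets $B$ and $\emptyset$ are constructible, and closedness with respect to the empty set is vacuous, so (C1) holds. Condition (C2) follows from~\eqref{eq:sparse}, and (C3) is trivial. As $U\subseteq A\cup B=B$, the set $U$ avoids $\partial B$. Finally, $\partial U\cap B\subseteq(Y\cap B)\cup P$ by~\eqref{eq:control}.
\end{subproof}

In the situation of Sublemma~\ref{sl:reset}, the set $B$ contains $U$ and so is non-empty. After replacing the configuration if necessary, we may therefore assume that $A\setminus B\ne\emptyset$. The set $Y$ is fixed from now on, and we write $g=g_Y$ and $h=h_Y$.

There are a $Y$-good set $A_0\subseteq A$ and a constructible set $F_0\subseteq A$ such that
\[
A\setminus B\not\subseteq A_0\qquad\text{and}\qquad A\setminus B\subseteq A_0\cup F_0.
\]
Indeed, if $A$ is constructible, take $A_0=\emptyset$ and $F_0=A$. Otherwise write $A=F_1\cup\dots\cup F_t$ as in Definition~\ref{def:good}. Let $i$ be the least index with $A\setminus B\subseteq F_1\cup\dots\cup F_i$, and take $A_0=F_1\cup\dots\cup F_{i-1}$ and $F_0=F_i$.

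We now make two extremal choices. First, let $A'$ be an inclusion-maximal $Y$-good set such that
\begin{equation}\label{eq:choice}
A_0\subseteq A'\subseteq A\qquad\text{and}\qquad A\setminus B\not\subseteq A'.
\end{equation}
The set $K=A\setminus(A'\cup B)$ is non-empty and contained in $F_0$. Second, let $B_0$ be an inclusion-minimal constructible set with $K\subseteq B_0\subseteq A$, and let $(B_1,B_2)$ be a splitting of $B_0$. By minimality, neither $B_1$ nor $B_2$ contains $K$. Since $K$ is disjoint from $A'\cup B$, we get
\begin{equation}\label{eq:miss}
K\not\subseteq A'\cup B'\qquad\text{for every }B'\in\{B,B_1,B_2\}.
\end{equation}

\begin{sublemma}\label{sl:closed}
The set $A'$ is $(Y,B')$-closed for every $B'\in\{B,B_1,B_2\}$.
\end{sublemma}

\begin{subproof}
Among the sets $H$ with $A'\subseteq H\subseteq A'\cup B'$, choose one that maximizes $g(H)$ and, subject to that, has maximum cardinality. It suffices to prove that $H=A'$. Put $T=H\cap B'$, so that $H=A'\cup T$.

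We first show that $H$ is $Y$-good. Let $T\subseteq Z\subseteq B'$. The choice of $H$ gives $g(H\cup Z)\le g(H)$. As $H\cup Z$ contains at least as many vertices of $Y$ as $H$ does, this implies $f(H\cup Z)\ge f(H)$. Since $H\cap Z=T$, submodularity gives $f(T)\le f(Z)$. Thus $T$ is tight in $B'$, and it is constructible by Lemma~\ref{lem:restrict}. We also have $g(H)\ge g(A')\ge0$, so $H=A'\cup T$ is $Y$-good.

Next we show that $H\subseteq A$. This is clear if $B'$ is $B_1$ or $B_2$. Suppose that $B'=B$ and $T\not\subseteq A$. As $A$ is $(Y,B)$-closed, we have $g(A\cup H)=g(A\cup T)<g(A)$. Then~\eqref{eq:super} gives $g(A\cap H)>g(H)$. But $A'\subseteq A\cap H\subseteq A'\cup B$, which contradicts the choice of~$H$.

Finally, $H$ does not contain $A\setminus B$, by~\eqref{eq:miss}. So $H$ is a $Y$-good set that contains $A'$ and satisfies the conditions in~\eqref{eq:choice}. The maximality of $A'$ gives $H=A'$.
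\end{subproof}

The landing set is
\[
S=U\cap(A\setminus A')\cap\Bigl(\partial A'\cup\partial B\cup\partial B_1\cup\partial B_2\cup\bigl(B_0\setminus(B_1\cup B_2)\bigr)\Bigr).
\]
By~\eqref{eq:good} and (C2), we have $f(A')\le2k$. The set $B_0\setminus(B_1\cup B_2)$ has at most one element, and it is empty unless $B_2=\emptyset$. Hence $|S|\le5k=\mu$.

The next sublemma shows that the gap between $g$ and $h$ pays for the cops placed on~$S$.

\begin{sublemma}\label{sl:pay}
If $B'\in\{B,B_1,B_2\}$ and $Z\subseteq B'$, then $h(Z)+|S\cap Z|\le h(Z\cap A')$.
\end{sublemma}

\begin{subproof}
If $Z\subseteq A'$, then $S\cap Z=\emptyset$ and equality holds. Otherwise,~\eqref{eq:super} and Sublemma~\ref{sl:closed} give
\[
g(Z)-g(Z\cap A')\le g(Z\cup A')-g(A')<0.
\]
As $|Y\cap Z|\ge|Y\cap Z\cap A'|$, this forces $f(Z)\ge f(Z\cap A')+1$. Since $h=g-\mu f$, we obtain $h(Z)-h(Z\cap A')<-\mu\le-|S|$.
\end{subproof}

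\begin{sublemma}\label{sl:guard}
The set $U\setminus S$ is disjoint from $\partial A'$, and from $\partial(A'\cup B')$ for every $B'\in\{B,B_1,B_2\}$.
\end{sublemma}

\begin{subproof}
Let $w\in U$ lie in one of these boundaries. Then $w\notin A'$ and $w\in\partial A'\cup\partial B\cup\partial B_1\cup\partial B_2$. To conclude that $w\in S$, it remains to check that $w\in A$. If $w\in\partial(A'\cup B)$, then $w\notin B$, and $w\in A$ because $U\subseteq A\cup B$. In the other cases $w$ has an in-neighbor in $A$, and $w\in A$ because $U\cap\partial A=\emptyset$.
\end{subproof}

Let $v\in U\setminus S$ be the vertex to which the robber runs, and let $U'$ be the corresponding outcome. Sublemma~\ref{sl:guard} has two consequences. First, $U'\cap\partial A'=\emptyset$. Second, if $v\in A'\cup B'$ for some $B'\in\{B,B_1,B_2\}$, then $U'\subseteq A'\cup B'$.

Observe also that every quadruple of the form $(A',B',Y,P')$ with $B'\in\{B,B_1,B_2\}$ satisfies (C1), by Sublemma~\ref{sl:closed}, and (C2), because $A'\subseteq A$. In the last two sublemmas it is therefore enough to verify (C3) and the third condition of~\eqref{eq:control}.

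\begin{sublemma}\label{sl:stay}
If $v\in A'\cup B$, then $(A',B,Y,P\cup(S\cap B))$ is a configuration that controls~$U'$.
\end{sublemma}

\begin{subproof}
Put $P'=P\cup(S\cap B)$, which is a subset of $B\setminus A'$. Let $Z\subseteq B$. We use (C3), the inclusion $S\subseteq A$, and Sublemma~\ref{sl:pay} applied to $Z\cap A$:
\[
h(Z)+|P'\cap Z|\le h(Z\cap A)+|S\cap Z\cap A|\le h(Z\cap A').
\]
This is (C3) for the new quadruple. By~\eqref{eq:round}, a vertex of $\partial U'\cap(A'\cup B)$ lies in $\partial U\cap(A\cup B)$ or in $S\cap B$. In both cases it lies in $Y\cup P'$.
\end{subproof}

\begin{sublemma}\label{sl:switch}
If $v\notin A'\cup B$, then $(A',B_i,Y,S\cap B_i)$ is a configuration that controls $U'$ for some $i\in\{1,2\}$.
\end{sublemma}

\begin{subproof}
We have $v\in K\subseteq B_0$. As $v\in U\setminus S$, the definition of $S$ shows that $v\in B_i$ for some $i\in\{1,2\}$. Condition (C3) follows from $S\cap A'=\emptyset$ and Sublemma~\ref{sl:pay}. Since $A'\cup B_i\subseteq A$, it follows from~\eqref{eq:round} that a vertex of $\partial U'\cap(A'\cup B_i)$ lies in $\partial U\cap A$ or in $S\cap B_i$. As $P\cap A=\emptyset$, we have $\partial U\cap A\subseteq Y$ by~\eqref{eq:control}, as required.
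\end{subproof}

In both cases the set $A'\cup B'$ of the new configuration is contained in $A\cup B$, and it misses a vertex of $K$ by~\eqref{eq:miss}. Hence the new configuration has size less than~$n$.
\end{proof}

\begin{lemma}\label{lem:strategy}
If $V$ is $k$-constructible, then $\dagw(D)\le20k^2+8k$.
\end{lemma}

\begin{proof}
The quadruple $(V,\emptyset,\emptyset,\emptyset)$ is a configuration that controls $V$. Starting from $U=V$, the cops repeatedly play the round given by Lemma~\ref{lem:step}. By Remark~\ref{rem:round}, the play is monotone and uses at most $(20k^2+3k)+5k$ cops. As long as the robber is free, the outcome is non-empty and the size of the configuration decreases. So he is caught within $|V|$ rounds.
\end{proof}

It remains to connect constructibility with the three games.

\begin{lemma}\label{lem:games}
If $V$ is not $k$-constructible, then $\vis(D)>k$, $\inr(D)>k$, and $\ent(D)>k-1$.
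\end{lemma}

\begin{proof}
The set $V$ is not covered. Call the vertex set of a strongly connected subdigraph a \emph{refuge} if it is not covered. A set that contains a refuge is not covered either. Lemma~\ref{lem:escape} with $W=V$ and $X=\emptyset$ shows that a refuge exists.

\smallskip
\noindent\textit{The visible game.}
The robber keeps $r_i$ in a refuge $C$ disjoint from $X_i$. When $X_{i+1}$ is announced, the set $W=\reach_{X_i\cap X_{i+1}}(r_i)$ contains $C$ and has its boundary in $X_{i+1}$. By Lemma~\ref{lem:escape}, the set $W\setminus X_{i+1}$ contains a refuge, and he runs there.

\smallskip
\noindent\textit{The inert game.}
Fix a strategy $X_0,\dots,X_t$ for $k$ cops. We show that for each $i$ there are a refuge $C$ disjoint from $X_i$ and a vertex $r\in C\cap R_i$ with the following property: the first of the sets $X_{i+1},\dots,X_t$ that meets $C$, if there is one, contains $r$. Such a vertex can be chosen in any refuge contained in $R_i$, which settles the case $i=0$.

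Suppose that $(C,r)$ is suitable for $i<t$. If $X_{i+1}$ avoids $C$, then the same pair is suitable for $i+1$. Otherwise $r\in R_i\cap X_{i+1}$. The set $W=\reach_{X_i\cap X_{i+1}}(r)$ then contains $C$, and $W\setminus X_{i+1}\subseteq R_{i+1}$. By Lemma~\ref{lem:escape}, the set $R_{i+1}$ contains a refuge, and we choose a new vertex in it. Thus $R_t\ne\emptyset$.

\smallskip
\noindent\textit{The entanglement game.}
Let the robber be at $r$, and let $X$ be the set occupied by the at most $k-1$ cops. He maintains that $W=\reach_X(r)$ contains a refuge. Lemma~\ref{lem:escape}, applied to $W$ and $X\cup\{r\}$, gives a refuge $C\subseteq W\setminus\{r\}$. Take a path from $r$ to $C$ in $D[W]$, and let $r'$ be its second vertex. After their move the cops occupy a set $X'\subseteq X\cup\{r\}$. So the robber can move to $r'$, and $C\subseteq\reach_{X'}(r')$. Hence he never gets stuck.
\end{proof}

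\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:others}]
Each of the three hypotheses implies that $V$ is $k$-constructible, by Lemma~\ref{lem:games}. The conclusion then follows from Lemma~\ref{lem:strategy}.
\end{proof}

\section{The proof of Theorem~\ref{th:kelly}}

We use the description of Kelly-width by orderings. Let $<$ be a linear order on $V$. The \emph{support} of a vertex $u$ is the set of vertices $w>u$ that can be reached from $u$ by a directed path whose internal vertices are all smaller than~$u$. In particular, it contains every out-neighbor of $u$ that is larger than~$u$.

\begin{theorem}[\cite{HK}]\label{th:hk}
A digraph has Kelly-width at most $m+1$ if and only if its vertices admit a linear order in which every support has size at most~$m$.
\end{theorem}

\begin{definition}[the digraph $D_m$]\label{def:dm}
We first build a tree of depth $m+1$ with root $\rho$, in which every node $u$ carries a set $\tau(u)$ of one or two nodes. Set $\tau(\rho)=\{\rho\}$. For every node $v$ of depth at most $m$ and every $w\in\tau(v)$, give $v$ exactly $2m+1$ children $c$ with $\tau(c)=\{v,w\}$.

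The vertices of $D_m$ are the nodes $u$ of this tree together with a \emph{shadow} $\bar u$ for each of them. Let $\Sigma(v)$ be the set of shadows of the children of $v$. For every node $u\ne\rho$ with parent $p$, the digraph $D_m$ has
\begin{itemize}
\item the arcs $p\to u$, $\bar u\to p$, and $\bar u\to\bar p$; and
\item an arc from $u$ to every vertex of $\Sigma(w)$, for each $w\in\tau(u)$.
\end{itemize}
\end{definition}

We count a node among its own ancestors and descendants. For $u\neq\rho$, the set $\tau(u)$ consists of the parent of $u$ and at most one other proper ancestor.

\begin{lemma}\label{lem:lower}
We have $\kw(D_m)\ge m+2$.
\end{lemma}

\begin{proof}
Suppose that some order $<$ has all its supports of size at most $m$. For a node $v$ of depth at most $m$, let $e(v)$ be the smallest node $u\ne\rho$ with $v\in\tau(u)$. All of $\Sigma(v)$ consists of out-neighbors of $e(v)$, so at most $m$ children $c$ of $v$ satisfy $\bar c>e(v)$. Likewise, at most $m$ children satisfy $c>v$. Thus for every $w\in\tau(v)$ there is a child $c$ of $v$ with
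\begin{equation}\label{eq:child}
\tau(c)=\{v,w\},\qquad c<v,\qquad\text{and}\qquad\bar c<e(v).
\end{equation}

Set $v_0=\rho$. Given $v_i$ with $i\le m$, take $w\in\tau(v_i)$ with $e(w)$ largest, and let $v_{i+1}$ be a child of $v_i$ as in~\eqref{eq:child}. By induction on $i$, the set $\tau(v_i)$ contains a node $w$ with $e(w)\ge e(v_j)$ for all $j<i$.

Let $u=v_{m+1}$, and let $w\in\tau(u)$ be such a node. For every $j\le m$ we have
\[
\bar v_{j+1}<e(v_j)\le e(w)\le u<v_j.
\]
The path $u\to\bar v_{m+1}\to\dots\to\bar v_{j+1}\to v_j$ therefore puts $v_j$ in the support of $u$. This support contains the $m+1$ nodes $v_0,\dots,v_m$, a contradiction. The lemma follows by Theorem~\ref{th:hk}.
\end{proof}

\begin{lemma}\label{lem:upper}
We have $\dagw(D_m)\le7$.
\end{lemma}

\begin{proof}
For a node $u$, let $L_u$ consist of the ancestors of $u$ and their shadows. Now let $u\ne\rho$ have parent $p$. Let $W_u$ consist of the descendants of $u$ together with all the sets $\Sigma(w)$ where $w$ is a descendant of $u$ or belongs to $\tau(u)$.

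If $v$ is a descendant of $u$, then every node of $\tau(v)$ is a descendant of $u$ or belongs to $\tau(u)$. It follows that
\[
\partial W_u\subseteq\{w,\bar w : w\in\tau(u)\}\subseteq L_p,
\]
and so $f(W_u)\le4$. Moreover, $|W_u\cap L_p|\le1$. Indeed, a common vertex must be the shadow of an ancestor of $p$ whose parent is the node of $\tau(u)\setminus\{p\}$.

Say that a set $U$ is \emph{at stage $u$} if $U\subseteq W_u\setminus L_p$ and $\partial U\subseteq L_p$. In that case $\partial U\subseteq\partial W_u\cup(W_u\cap L_p)$, so $f(U)\le5$. We also say that $V$ is at stage $\rho$.

At stage $u$ the cops play the round with landing set $U\cap\{u,\bar u\}$, which takes at most $7$ cops. By~\eqref{eq:round}, the outcome $U'$ avoids $L_u$ and has its boundary in $L_u$. Let $v$ be the vertex to which the robber runs. If $v\in\Sigma(w)$ for some $w\in\tau(u)\cup\{u\}$, then both out-neighbors of $v$ lie in $L_u$. In that case $U'=\{v\}$, and three cops catch him in the next round. Otherwise $v\in W_c$ for a child $c$ of $u$. As $\partial W_c\subseteq L_u$, we get $U'\subseteq W_c$, so $U'$ is at stage $c$. Since the tree is finite, the robber is eventually caught.
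\end{proof}

The bound on $\inr(D_m)$ comes from a converse to Lemma~\ref{lem:games}, which holds in every digraph.

\begin{lemma}\label{lem:inert}
If $V$ is $k$-constructible, then $\inr(D)\le2k$.
\end{lemma}

\begin{proof}
We prove the following for every constructible set $B$, by induction on $|B|$. If the contaminated set $R$ avoids $\partial B$, then $2k$ cops can reduce it to a subset of $R\setminus B$. The lemma is the case $B=V$.

Assume that $B\ne\emptyset$, and let $(B_1,B_2)$ be a splitting of $B$. Put $Q=\partial B_1\cup\partial B_2$ if $B=B_1\cup B_2$, and $Q=\partial B\cup(B\setminus B_1)$ otherwise. In both cases $|Q|\le2k$, $B\subseteq B_1\cup B_2\cup Q$, and
\[
\partial B\cup\partial B_1\cup\partial B_2\subseteq Q\subseteq B\cup\partial B.
\]
The cops first move to $\partial B$, which leaves $R$ unchanged. They then move to~$Q$. Contamination spreads only inside $B$, so the new contaminated set lies in $(R\cup B)\setminus Q$. We can now apply the induction hypothesis to $B_1$ and then to $B_2$. What remains contaminated lies in $(R\cup B)\setminus(Q\cup B_1\cup B_2)\subseteq R\setminus B$.
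\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:kelly}]
The bounds on $\kw(D_m)$ and $\dagw(D_m)$ are Lemmas~\ref{lem:lower} and~\ref{lem:upper}. Since $\vis(D_m)\le\dagw(D_m)\le7$, the vertex set of $D_m$ is $7$-constructible by Lemma~\ref{lem:games}. Lemma~\ref{lem:inert} then gives $\inr(D_m)\le14$.
\end{proof}

\end{document}
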